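\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\D{\mathcal D}
\newcommand\U{\mathcal U}
\newcommand\cS{\mathcal S}
\newcommand\cP{\mathcal P}
\newcommand\cB{\mathcal B}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\cK{\mathcal K}
\newcommand\sV{\mathsf V}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Speh representations with an orthogonal period}
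\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 22E35}
\keywords{Distinguished representation, orthogonal group, Speh representation, unitary dual}

\begin{abstract}
Let $F$ be a $p$-adic field with $p$ odd. We classify the irreducible unitary representations of $\GL_n(F)$ that are distinguished by an orthogonal group. They are the products of twisted Speh representations $\U(\delta,j)$ in which every discrete series $\delta$ has central character trivial at $-1$. We also compute the multiplicity of each Speh representation in the space of smooth functions on nondegenerate quadratic forms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a finite extension $F$ of $\mathbb Q_p$, where $p$ is odd. The group $G_n=\GL_n(F)$ acts with finitely many orbits on the space $X_n$ of nondegenerate symmetric bilinear forms on $F^n$, and the stabilizers are the orthogonal groups $\Or(x)$. We study the multiplicity
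\[
m(\pi)=\dim\Hom_{G_n}(\pi,C^\infty(X_n))=\sum_{x\in G_n\backslash X_n}\dim\Hom_{\Or(x)}(\pi,1)
\]
of an irreducible unitary representation $\pi$. Such a representation is a product of unramified twists of Speh representations $\U(\delta,j)$, with $\delta$ in the discrete series. We prove in Theorem~\ref{thm-unitary} that $m(\pi)\neq0$ exactly when each $\delta$ in this product is \emph{even}, meaning that its central character is trivial at $-1$.

This rests on Theorem~\ref{thm-speh}, which gives the multiplicity of every Speh representation. Let $\delta$ be the generalized Steinberg representation $\St(\rho,k)$. If the supercuspidal representation $\rho$ is even, then $m(\U(\delta,j))$ equals
\[
(k+1)^2,\qquad 2(k+1)^2-1,\qquad 2(k+1)^2
\]
according as $j=1$, $j=2$ or $j\geq3$. If $\rho$ is odd, the multiplicity is one for even $k$ and zero for odd $k$. For the trivial representation we recover the numbers $4,7,8,8,\dots$ of isometry classes of quadratic forms.

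The corresponding classification for the symplectic group is due to Offen and Sayag \cite{OS1,OS2}, and for the quasi-split unitary group to Feigon, Lapid and Offen \cite{FLO}. The orthogonal case goes back to Jacquet \cite{Ja}, who proposed that orthogonal periods detect lifts from the metaplectic double cover. Supercuspidal representations were treated in increasing generality in \cite{HM,HL,Ha}, and finally by Zou \cite{Zo}, who found $m(\rho)=4$ for even $\rho$. Wang and Zou \cite{WZ} proved that the Steinberg representation of $G_n$ has multiplicity $(n+1)^2$, and stated a conjecture for tempered representations. All of these results have $j=1$. We compute $m(\delta)$ along the way, but our subject is the non-generic case $j\geq2$, where we know of no earlier computation except for characters.

We start from Smith's proof \cite{Sm} that $\U(\delta,2)$ is relatively discrete for the symplectic group. That proof replaces $\U(\delta,2)$ by $\nu^{1/2}\delta\times\nu^{-1/2}\delta$ and applies the Geometric Lemma. Each term is then either controlled by Casselman's inequalities for $\delta$ or shown to carry no invariant form. The form on $\U(\delta,2)$ is that of Heumos and Rallis \cite{HR}, which descends because the generic constituent has none.

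For orthogonal groups, Casselman's inequalities remove every non-open orbit from a standard module. When $\rho$ is odd, the argument by non-distinction completes the proof. When $\rho$ is even it fails, because the generic constituent is distinguished, and we must find forms satisfying $j-1$ overlapping vanishing conditions. We show that these conditions are governed by the tensor square of the six-vertex $R$-matrix. Each condition can be met in either tensor factor, and the solutions alternate between the two.

The functional equations behind this were studied by Hironaka \cite{Hi}. Chinta and Offen \cite{CO} related them to metaplectic Whittaker functions, in which Brubaker, Buciumas and Bump \cite{BBB} found quantum affine $R$-matrices. These works suggested the factorization, although we do not use their results. Our use of the ladder presentation of \cite{LM} follows \cite{FLO}, and our treatment of types builds on \cite{Se,Zo}. We do not treat $p=2$, the individual terms of the sum defining $m(\pi)$, or the exact multiplicity of a general product of Speh representations.

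The paper is arranged as follows. Sections~\ref{sec-notation} and~\ref{sec-speh} collect notation and facts on Speh representations. Section~\ref{sec-standard} treats standard modules and obtains a necessary condition for distinction. Section~\ref{sec-types} reduces the case of even $\rho$ to Iwahori-spherical representations over an extension of $F$. The main results are proved in Section~\ref{sec-main}.

\section{Notation and terminology}\label{sec-notation}
Representations are smooth and complex. We write $\nu=|\det|$, and $\pi_1\times\dots\times\pi_r$ for normalized induction from a block upper triangular parabolic subgroup. A representation with a central character is even or odd according to the value of that character at $-1$. For irreducible $\pi$, let $e(\pi)$ be the real number such that $\nu^{-e(\pi)}\pi$ has unitary central character. We use the fact that $\pi({}^tg^{-1})$ defines the contragredient $\wt\pi$, both over $F$ \cite{GK} and over finite fields.

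\subsection{Distinguished representations}
The action on $X_n$ is $(g\cdot x)(v,v')=x(g^{-1}v,g^{-1}v')$. Write $\cS$ for locally constant functions of compact support, and put
\[
\D(\pi)=\Hom_{G_n}(\pi,C^\infty(X_n))\cong\Hom_{G_n}(\cS(X_n),\wt\pi).
\]
This space is finite dimensional when $\pi$ has finite length \cite{De}. We write $m(\pi)$ for its dimension and call $\pi$ distinguished if $m(\pi)\ne0$. Let $H_i(\pi)$ be the direct sum, over $x\in G_n\backslash X_n$, of the smooth homology groups $H_i(\Or(x),\pi)$. Then $\D(\pi)$ is dual to $H_0(\pi)$. Unramified twists do not change these spaces. Since $-1\in\Or(x)$, an odd representation is not distinguished.

\subsection{Involutions of pro-$p$ groups}
\begin{lem}\label{lem-glauberman}
Let $\tau$ be an involution of a pro-$p$ group $\Gamma$, and let $\wt\Gamma=\Gamma\rtimes\langle\tau\rangle$.
\begin{enumerate}
\item If $\wt\Gamma$ acts continuously on a compact space $Y$ and $\Gamma$ is transitive, then $Y^\tau$ is a single nonempty $\Gamma^\tau$-orbit.
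\item If $R$ is a finite dimensional representation of $\wt\Gamma$, then
\[
\tr(\tau\mid R^\Gamma)=\int_{\Gamma^\tau}\tr R(\tau c)\,dc,
\]
where $\Gamma^\tau$ has volume one.
\item If $R|_\Gamma$ is irreducible, there are a sign $\epsilon$ and an irreducible representation $R_\tau$ of $\Gamma^\tau$ with $\tr R(\tau c)=\epsilon\tr R_\tau(c)$ for all $c\in\Gamma^\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
We may pass to finite quotients. Parts (1) and (3) are due to Glauberman \cite[Chapter 13]{Is}. The left side of (2) is the average of $\tr R$ over $\tau\Gamma$. Each element of $\tau\Gamma$ is uniquely a commuting product of a $\Gamma$-conjugate of $\tau$ and an element of $\Gamma$, which gives (2).
\end{proof}

\section{Speh representations}\label{sec-speh}
Let $\rho$ be an irreducible unitary supercuspidal representation. Denote by $\St(\rho,k)$ the unique irreducible subrepresentation of $\nu^{(k-1)/2}\rho\times\dots\times\nu^{(1-k)/2}\rho$. It is also the unique irreducible quotient of the product in the reverse order, and every discrete series has this form \cite{Ze}. It is odd exactly when $\rho$ and $k$ are both odd. A factor $\St(\rho,0)$ is to be omitted.

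A \emph{standard module} is a product $\delta_1\times\dots\times\delta_r$ of essentially square integrable representations with $e(\delta_1)\geq\dots\geq e(\delta_r)$. For $\delta=\St(\rho,k)$, the Speh representation $\U(\delta,j)$ is the irreducible quotient of the standard module
\[
\Sigma(\delta,j)=\nu^{(j-1)/2}\delta\times\dots\times\nu^{(1-j)/2}\delta.
\]
For $j=2$ there is an exact sequence
\begin{equation}\label{eq-length-two}
0\to\St(\rho,k+1)\times\St(\rho,k-1)\to\nu^{1/2}\delta\times\nu^{-1/2}\delta\to\U(\delta,2)\to0
\end{equation}
whose outer terms are irreducible. In $\nu^{-1/2}\delta\times\nu^{1/2}\delta$ the subrepresentation and the quotient are exchanged.

For $1\le i<j$, let $\cK_i\subset\Sigma(\delta,j)$ be obtained by replacing the factors in positions $i$ and $i+1$ by the subrepresentation given by \eqref{eq-length-two}. Each $\cK_i$ is a standard module. By \cite[Theorem 1]{LM},
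\begin{equation}\label{eq-ladder}
\U(\delta,j)=\Sigma(\delta,j)\big/(\cK_1+\dots+\cK_{j-1}).
\end{equation}

Tadi\'c \cite{Ta} proved that every irreducible unitary representation of $G_n$ has the form
\begin{equation}\label{eq-tadic}
\pi=\nu^{\alpha_1}\U(\delta_1,j_1)\times\dots\times\nu^{\alpha_t}\U(\delta_t,j_t)
\end{equation}
with real $\alpha_i$. The factors of the standard module of $\pi$ are those of the $\nu^{\alpha_i}\Sigma(\delta_i,j_i)$, suitably ordered.

\section{Standard modules and metic representations}\label{sec-standard}
Let $P$ be the stabilizer of the standard flag $0=V_0\subset\dots\subset V_r=F^n$ of some type. Let $\pi=\sigma_1\times\dots\times\sigma_r$ be induced from $P$, with each $\sigma_a$ of finite length.

\subsection{The open orbits}
Let $X^\circ\subset X_n$ consist of the forms that are nondegenerate on every $V_a$. For $x\in X^\circ$, let $x_a$ be the restriction of $x$ to $V_a\cap V_{a-1}^\perp\cong V_a/V_{a-1}$. Let $\xi_P(x)$ be the product of real powers of the $|\det x_a|$ that satisfies $\xi_P(p\cdot x)=\delta_P^{1/2}(p)\xi_P(x)$ for $p\in P$.

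By Frobenius reciprocity, each $\lambda\in\D(\pi)$ determines a unique element $\mu=\res\lambda$ of $\bigotimes_a\D(\sigma_a)$ such that
\begin{equation}\label{eq-res}
\lambda(f)(x)=\int_{P\backslash G_n}\mu(f(g))\big((g\cdot x)_1,\dots,(g\cdot x)_r\big)\,\xi_P(g\cdot x)\,dg
\end{equation}
whenever $f$ is supported in $\{g:g\cdot x\in X^\circ\}$. The map $\res$ is natural in each $\sigma_a$. By Fubini's theorem it is compatible with induction in stages.

\subsection{The exponents of the other orbits}
For a flag $(V_a)$ and any $x\in X_n$, put
\[
V_{ab}=(V_a\cap V_{b-1}^\perp+V_{a-1})/(V_a\cap V_b^\perp+V_{a-1}),\qquad n_{ab}=\dim V_{ab}.
\]
The form $x$ puts $V_{ab}$ and $V_{ba}$ in perfect duality. The $\Or(x)$-orbit of the flag is determined by the $n_{ab}$ and the isometry classes of the $V_{aa}$. It is open exactly when $n_{ab}=0$ for $a\ne b$.

The restriction of $\pi$ to $\Or(x)$ has a finite filtration indexed by these orbits, with open orbits giving subrepresentations and closed orbits giving quotients. By the Geometric Lemma \cite{Of} and Shapiro's lemma \cite[\S1]{BD}, the homology of the piece attached to an orbit is
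\begin{equation}\label{eq-orbit}
H_*\Big(\prod_a\Or(V_{aa})\times\prod_{a<b}\GL(V_{ab}),\ \sigma'\otimes\prod_{a<b}|\det g_{ab}|\Big).
\end{equation}
Here $g_{ab}\in\GL(V_{ab})$ acts dually on $V_{ba}$. The representation $\sigma'$ is the normalized Jacquet module of $\bigotimes\sigma_a$ for the filtrations of the $V_a/V_{a-1}$ whose successive quotients, from the bottom, are $V_{ar},\dots,V_{a1}$.

The character in \eqref{eq-orbit} is the ratio of the two modulus characters involved. Blocks of the Lie algebra that are moved by the involution cancel in this ratio. The block $\Hom(V_{ba},V_{ab})$ contributes the square root of the ratio of the absolute determinants of $g_{ab}$ on $\mathrm{Sym}^2V_{ab}$ and on $\wedge^2V_{ab}$, which is $|\det g_{ab}|$.

\begin{prop}\label{prop-standard}
Assume that either
\begin{enumerate}
\item $\pi$ is a standard module, or
\item the $\sigma_a$ are characters, and every exponent in the cuspidal support of $\sigma_a$ exceeds every exponent in that of $\sigma_{a+1}$.
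\end{enumerate}
Then \eqref{eq-orbit} vanishes in all degrees for every non-open orbit. In particular, $\res:\D(\pi)\to\bigotimes_a\D(\sigma_a)$ is bijective.
\end{prop}
\begin{proof}
Suppose that $\sigma'\neq0$. It is then a tensor product of irreducible representations of the groups $\GL(V_{ab})$, with exponents $e_{ab}$, say. Let $z$ act on $V_{ab}$ by $\varpi_F^{b-a}$, where $\varpi_F$ is a uniformizer. This is a central element of the group in \eqref{eq-orbit}. It acts on the coefficients by a scalar of absolute value $|\varpi_F|^{A+B}$, where
\[
A=\sum_{a,b}n_{ab}(b-a)e_{ab},\qquad B=\sum_{a<b}n_{ab}(b-a).
\]
For a non-open orbit $B>0$, so it suffices to show that $A\geq0$.

In case (2) we have $e_{ab}>e_{ba}$ for $a<b$, and this is clear. In case (1), put $e_a=e(\sigma_a)$. The central character of $\sigma_a$ and Casselman's inequalities give
\[
\sum_bn_{ab}(e_{ab}-e_a)=0,\qquad\sum_bn_{ab}\,b\,(e_{ab}-e_a)\geq0.
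\]
Hence $A\geq\sum_{a,b}n_{ab}(b-a)e_a=\sum_{a<b}n_{ab}(b-a)(e_a-e_b)\geq0$.
\end{proof}

\subsection{Metic representations}
\begin{defn}
An irreducible representation is \emph{metic} if every factor of its standard module is even.
\end{defn}
The word comes from the metaplectic correspondence of Flicker and Kazhdan \cite{FK}. We use no property of the covering group.

\begin{prop}\label{prop-metic}
Every irreducible distinguished representation is metic.
\end{prop}
\begin{proof}
Its standard module is distinguished. By Proposition~\ref{prop-standard}, so is each factor, and these factors are therefore even.
\end{proof}

\section{Types and parahoric orbits: structure of $\cS(X_n)$}\label{sec-types}
Let $\rho$ be an even supercuspidal representation of $G_d$. Let $r\geq1$, and put $G=G_{rd}$ and $X=X_{rd}$. We describe the component of $\cS(X)$ in the Bernstein block of $\rho^{\otimes r}$.

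\subsection{Simple types}
By Zou's selfdual type theorem \cite[\S4]{Zo}, $\rho$ contains a maximal simple character $\theta_0$, attached to a simple stratum $[\mathfrak a_0,\beta]$, with the following property. There is a nondegenerate symmetric form on $F^d$ whose adjoint anti-involution fixes $\beta$, stabilizes $\mathfrak a_0$ and fixes $\theta_0$.

Let $E=F[\beta]$, with uniformizer $\varpi$ and residue field $\FF$ of order $q$. In depth zero, $E=F$ and $\theta_0$ is trivial. Let $K/E$ be unramified of degree $f=d/[E:F]$, and put $Q=q^f$. Identify $F^d$ with $K$ as an $E$-space so that $\mathfrak a_0$ stabilizes $\cO_K$. Fix a nonzero $F$-linear map $t:E\to F$. The form $t(\tr_{K/E}vv')$ differs from Zou's by an element of $E^\times\GL_{\cO_E}(\cO_K)$. This group normalizes $\theta_0$, so the new form has the same property.

Equip $F^{rd}=K^r$ with the form $\langle v,v'\rangle=t(\tr_{K/E}\sum_iv_iv'_{r+1-i})$, and let $\dagger$ be its adjoint anti-involution. It preserves the groups
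\[
G_K=\GL_r(K)\ \subset\ G_E=\GL_E(K^r)\ \subset\ G.
\]
Through $y\mapsto\langle y^{-1}\,\cdot\,,\cdot\,\rangle$, their sets of $\dagger$-fixed points $X_K\subset X_E\subset X$ are the spaces of nondegenerate symmetric forms over $K$, $E$ and $F$. The action becomes $g\cdot y=gyg^\dagger$. Lemma~\ref{lem-glauberman}(1), applied to $\Gamma\times\Gamma$, gives the following for a pro-$p$ subgroup $\Gamma$ of any of the three groups:
\begin{equation}\label{eq-cosets}
\text{the $\dagger$-fixed points of a $\dagger$-stable coset $\Gamma g\Gamma^\dagger$ form one $\Gamma$-orbit.}
\end{equation}

Let $\Pi=\left(\begin{smallmatrix}0&1_{r-1}\\ \varpi&0\end{smallmatrix}\right)\in G_K$ and $L_i=\Pi^i\cO_K^r$. The monomial matrices in $G_K$ whose nonzero entries are powers of $\varpi$ form the extended affine Weyl group $\wt W$. Let $S=\{s_i:i\in\Z/r\}$ be its set of simple reflections, numbered so that $s_i$ moves $L_i$. When $r=1$, statements about $S$ are void.

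For $I\subsetneq S$, let $\cP_I$ be the stabilizer in $G_E$ of the $L_i$ with $s_i\notin I$, and let $\cB_I=\cP_I\cap G_K$. We omit the subscript when $I$ is empty, and write $\cP_*$ for the stabilizer of $L_0$ alone. A superscript $1$ denotes the pro-unipotent radical. Let $\mathfrak a$ be the hereditary $\cO_F$-order of the $\cO_E$-lattice chain $(L_i)$, and put $\wt J=\cP\,U^1(\mathfrak a)$.

Let $H^1\subset J^1\subset J=\cP_*J^1$ be the groups attached in \cite{BK} to $\beta$ and $\cP_*$. Let $\theta$ be the transfer of $\theta_0$ to $H^1$, and let $\eta$ be the unique irreducible representation of $J^1$ containing $\theta$. These groups are $\dagger$-stable by transport of structure. In the Iwahori decomposition of $H^1$, the character $\theta$ is $\theta_0^{\otimes r}$ on the diagonal blocks and is trivial on the unipotent parts \cite[\S7.1]{BK}. Thus $\theta\circ\dagger=\theta$. We need four more facts from \cite{BK}.
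\begin{enumerate}
\item[(T1)] The intertwining space of $g\in G$ for $\eta$ has dimension one if $g\in J^1G_EJ^1$, and is zero otherwise (5.1.8). The representation $\eta$ has a $\beta$-extension $\kappa$ to $J$, which may be twisted by any character of the determinant on $J/J^1=\GL_{rf}(\FF)$ (5.2.2).
\item[(T2)] For $g\in G_E$ we have $U^1(\mathfrak a)gU^1(\mathfrak a)\cap G_E=\cP^1g\cP^1$ and $J^1gJ^1\cap G_E=\cP_*^1g\cP_*^1$ (1.6.1).
\item[(T3)] For some cuspidal representation $\sigma$ of $\GL_f(\FF)$, the representation $\lambda=\kappa\otimes\sigma^{\otimes r}$ of $\cP J^1$ is a type for our block. Its induction $\wt\lambda$ to $\wt J$ is irreducible. It is also induced from a representation $\lambda_P$ of a subgroup $J_P$, with $J_PU^1(\mathfrak a)=\wt J$, whose restriction to the diagonal blocks is the $r$-th tensor power of a type in $\rho$ (5.5.13, 7.2.17).
\item[(T4)] The Hecke algebra of $\wt\lambda$ is isomorphic to $\cH=\cH(G_K,\cB)$, with $T_w$ supported on $\wt Jw\wt J$. The $T_s$ with $s\ne s_0$ generate the Hecke algebra of $\sigma^{\otimes r}$ in $\GL_{rf}(\FF)$ (5.6.6). The resulting equivalence $\pi\mapsto\pi_K$ between our block and the Iwahori block of $G_K$ respects parabolic induction, twisting by $\nu^s$, and essentially square integrable representations (\S\S7.5--7.7).
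\end{enumerate}

\begin{lem}\label{lem-kappa}
One can choose $\kappa$ so that $\sigma$ is even and there is an isomorphism of representations of $\cP_*$
\[
\Hom_{J^1}(\kappa,\cS(X))\cong\cS(X_E)^{\cP_*^1}.
\]
For $y\in X_E$, it matches the parts supported on $J^1\cdot y$ and on $\cP_*^1\cdot y$.
\end{lem}
\begin{proof}
Let $y\in X$, and let $\Gamma=\{(g_1,g_2)\in J^1\times J^1:g_1yg_2^\dagger=y\}$. Since $g\mapsto\eta((g^\dagger)^{-1})$ is contragredient to $\eta$, the space $(\eta\otimes\eta)^\Gamma$ is the intertwining space of $y$. The exchange $\tau$ of the two factors preserves $\Gamma$, with fixed subgroup $J^1\cap\Or(y)$. Squaring is a measure preserving bijection of a pro-$p$ group, so Lemma~\ref{lem-glauberman}(2) gives
\[
\tr\big(\tau\mid(\eta\otimes\eta)^\Gamma\big)=\int_{J^1\cap\Or(y)}\tr\eta(c^2)\,dc=\dim\eta^{J^1\cap\Or(y)}.
\]
By (T1), this dimension is one if $y\in J^1G_EJ^1$ and zero otherwise. By (T2) and \eqref{eq-cosets}, the $J^1$-orbits of the first kind correspond bijectively to the $\cP_*^1$-orbits in $X_E$. The isomorphism therefore exists if, for all $y\in X_E$, the character $\chi_y$ of $\cP_*\cap\Or(y)$ on the line $\kappa^{J^1\cap\Or(y)}$ is trivial.

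Let $z\in\cP_*\cap\Or(y)$ have order two. Apply Lemma~\ref{lem-glauberman}(3) to $J^1$, and then Lemma~\ref{lem-glauberman}(2) to $J^1\cap\Or(y)$. We find that $\chi_y(z)$ and $\tr\kappa(z)$ are both nonnegative multiples of the same sign, and the latter is nonzero. So
\begin{equation}\label{eq-sign}
\chi_y(z)=\operatorname{sgn}\tr\kappa(z).
\end{equation}
All reflections in $\cP_*$ are conjugate. After twisting $\kappa$, we may assume that they have positive trace. The orthogonal group of a non-dyadic lattice is generated by reflections \cite[92:4]{OM}, so every $\chi_y$ is trivial.

Finally, let $z=\diag(-1,1,\dots,1)\in G_K$. It fixes a diagonal form, so $\tr\kappa(z)>0$ by \eqref{eq-sign}. Thus $\tr\lambda(z)$ has the sign of $\sigma(-1)$. On the other hand $\tr\lambda_P(z)>0$, because $\rho$ is even. By Lemma~\ref{lem-glauberman}(1), the $z$-fixed cosets in $\wt J/\cP J^1$ and in $\wt J/J_P$ have representatives commuting with $z$. Hence $\tr\wt\lambda(z)$ is a positive multiple of both traces, and $\sigma$ is even.
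\end{proof}

\subsection{Finite groups}
Let $Z(\sigma,a)$ be the constituent of the $a$-fold product $\sigma\times\dots\times\sigma$ that corresponds to the character $T_s\mapsto Q$ of its Hecke algebra. Since $\sigma$ is even, Henderson's formula \cite[\S4]{He} for the one-row partition $(a)$ reads
\begin{equation}\label{eq-henderson}
\dim Z(\sigma,a)^{\Or(\bar y)}=1
\end{equation}
for every nondegenerate symmetric form $\bar y$ on $\FF^{af}$.

Let $a=2$ and $\bar H=\Or(\bar y)$. View $\sigma\times\sigma$ as the space of sections $W\mapsto\sigma(W)\otimes\sigma(\FF^{2f}/W)$ over the $f$-dimensional subspaces $W$, with its natural inner product. By cuspidality and \eqref{eq-henderson}, $(\sigma\times\sigma)^{\bar H}$ is a sum of lines, one for each orbit of nondegenerate or totally isotropic $W$. There are two nondegenerate orbits, and there is an isotropic orbit when $\bar y$ is split. Let $T$ be the Hecke generator, so that $(T+1)(T-Q)=0$. By \eqref{eq-henderson}, the orthogonal projection $e=(T+1)/(Q+1)$ has rank one on $(\sigma\times\sigma)^{\bar H}$.

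\begin{lem}\label{lem-rank-two}
If $\bar y$ is split, the diagonal entries of $e$ are $\frac2{Q+1}$ at the isotropic orbit and $\frac{Q-1}{2(Q+1)}$ at each other orbit. If $\bar y$ is not split, both are $\frac12$.
\end{lem}
\begin{proof}
The operator $T$ is a multiple of $T'\phi(W)=\sum\phi(W')$, summed over the $q^{f^2}$ complements $W'$ of $W$. Comparing the traces of $T^2$ and $T'^*T'$ shows that the multiple has absolute value $q^{-f(f-1)/2}$.

Let $\bar y$ be split. Label the isotropic orbit by $0$ and the others by $i=1,2$, and let $N_0,N_i$ be their sizes. Take invariant sections $\phi_0,\phi_i$ of pointwise norm one on these orbits, and compute matrix entries in the corresponding orthonormal basis.

An isotropic $W$ has $q^{f(f-1)/2}$ isotropic complements. They form one orbit under the unipotent radical of the stabilizer of $W$, and each contributes to $T'\phi_0(W)$ the same unit multiple of $\phi_0(W)$. So $|T_{00}|=1$.

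The isotropic complements of a subspace $W$ of type $i$ are the graphs of the anti-isometries $W^\perp\to W$. The group $O_i=\Or(W)$ permutes them simply transitively. Each contributes to $\langle T'\phi_0(W),\phi_i(W)\rangle$ the same number, of absolute value $(\dim\sigma)^{-1/2}$. Since $N_i|O_i|^2=|\bar H|$,
\[
|T'_{i0}|^2=\frac{N_i|O_i|^2}{N_0\dim\sigma}=\frac{q^{f(f-1)/2}\,|\GL_f(\FF)|}{\dim\sigma}=q^{f(f-1)}(Q-1).
\]
Thus $|T_{i0}|^2=Q-1$. As $e$ has rank one, $e_{00}e_{ii}=|e_{i0}|^2\neq0$. This excludes $T_{00}=-1$, so $T_{00}=1$ and the stated values follow.

If $\bar y$ is not split, we exhibit a symmetry that commutes with $e$ and exchanges the two lines. When $W\not\cong W^\perp$, use $W\mapsto W^\perp$ followed by complex conjugation. This map normalizes the action of $\GL_{2f}(\FF)$, so it preserves the two constituents of $\sigma\times\sigma$, whose dimensions differ. When $W\cong W^\perp$, we have $W\not\cong-W$ because $\bar y$ is not split. A similitude of $\bar y$ with multiplier $-1$ then exchanges the orbits.
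\end{proof}

\subsection{Parahoric orbits}
Let $y\in X_E$, and let $\cP'=y\cP_I^\dagger y^{-1}$. The image of $\cP_I\cap\cP'$ in $\cP_I/\cP_I^1$ is a parabolic subgroup. Its unipotent radical $\bar N$ is the image of $\cP_I\cap\cP'^1$. Its Levi quotient $\bar L$ is the product of the general linear groups of the graded pieces obtained by refining the lattice chain of $\cP_I$ by the $y$-dual chain.

The form $y$ puts some of these pieces in duality in pairs, and induces nondegenerate symmetric \emph{residue forms} on the others. Let $\vartheta$ be the resulting involution of $\bar L$.

\begin{lem}\label{lem-orbits}
The $\cP_I$-orbits in $X_E\cap\cP_Iy\cP_I^\dagger$ are classified by the isometry classes of the residue forms. The image of $\cP_I\cap\Or(y)$ in $\cP_I/\cP_I^1$ is $\bar L^\vartheta\bar N$. The map $\cB_I\backslash X_K\to\cP_I\backslash X_E$ is injective. For $I=\emptyset$, its image consists of the orbits with $\bar N=1$.
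\end{lem}
\begin{proof}
By \eqref{eq-cosets}, the $\cP_I^1$-orbits in question are the $\dagger$-fixed points of the set $\cP_I^1\backslash\cP_Iy\cP_I^\dagger/\cP_I^{1\dagger}$. This set is the quotient of $(\cP_I/\cP_I^1)^2$ by the subgroup of pairs in $(\bar L\bar N)^2$ whose images in $\bar L$ correspond under $\vartheta$. The map $\dagger$ exchanges the two factors. Its fixed set is therefore induced from the $\bar L\bar N$-set $\{l\in\bar L:l\vartheta(l)=1\}$, on which $\bar N$ acts trivially. This proves the first two assertions.

They also hold over $K$. For $y\in X_K$, the graded pieces over $K$ and $E$ are the same, and the residue forms are related by the trace. The trace gives a bijection between the two isometry classes of dimension $a\geq1$ over the residue field of $K$ and the two of dimension $af$ over $\FF$. Double cosets record the relative position of lattice chains, so injectivity follows. For $I=\emptyset$, we have $\bar N=1$ exactly when no graded piece is refined, that is, when $y\in\cP\wt W\cP$. This gives the last assertion.
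\end{proof}

\begin{prop}\label{prop-reduction}
The $\cH$-modules $M=\Hom_{\wt J}(\wt\lambda,\cS(X))$ and $M^K=\cS(X_K)^{\cB}$ are isomorphic. Hence
\[
\Hom_G(\cS(X),\pi)\cong\Hom_{G_K}(\cS(X_K),\pi_K)
\]
for every $\pi$ in the block of $\rho^{\otimes r}$.
\end{prop}
\begin{proof}
Lemma~\ref{lem-kappa} gives an isomorphism $M\cong\Hom_{\cP}(\sigma^{\otimes r},\cS(X_E))$ that commutes with $T_s$ for $s\ne s_0$. By (T2) and \eqref{eq-cosets}, it matches the decompositions by $\wt J$-orbits and by $\cP$-orbits. By Lemma~\ref{lem-orbits}, cuspidality and \eqref{eq-henderson},
\[
M=\bigoplus_{\omega\in\cB\backslash X_K}M_\omega,\qquad\dim M_\omega=1.
\]
The module $M^K$ has the same decomposition, by characteristic functions. For a $\cB_I$-orbit $\xi$, put $M_\xi=\bigoplus_{\omega\subset\xi}M_\omega$. We claim the following.
\begin{enumerate}
\item[(a)] If $I=\{s\}$, then $M_\xi$ is stable under $T_s$. For a suitable choice of generators of its lines, $T_s$ has the same matrix as on $M^K_\xi$.
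\item[(b)] If $I$ is a maximal proper subset of $S$, then $M_\xi$ contains a nonzero vector on which $T_s=Q$ for all $s\in I$.
\end{enumerate}
In both modules, $T_\Pi$ permutes the lines as $\Pi$ permutes the orbits, and it permutes the $T_s$ cyclically by conjugation. So we may assume that $s_0\notin I$ and compute in $\Hom_{\cP}(\sigma^{\otimes r},\cS(X_E))$. By the injectivity in Lemma~\ref{lem-orbits}, $M_\xi$ is the part supported on the single orbit $\cP_I\cdot\xi$. It is therefore stable under $T_s$ for $s\in I$.

For (a), suppose first that $\bar N\ne1$ for $\cP_I$ and $\xi$. Then $\xi$ consists of two $\cB$-orbits, lying in the double cosets of $w$ and $sws^\dagger$, where $\ell(sws^\dagger)=\ell(w)+2$. As $\cP s\cP w\cP s^\dagger\cP=\cP sws^\dagger\cP$, the invertible operator $T_s$ maps the first line onto the second. The quadratic relation then determines its matrix.

If $\bar N=1$, the unique graded piece of dimension $2f$ carries a residue form, and $M_\xi$ is the module of Lemma~\ref{lem-rank-two}. That lemma also applies to the trivial character of $\GL_1$ over the residue field of $K$, and so to $M^K_\xi$. A projection of rank one with nonzero diagonal entries is determined by them up to diagonal conjugation. This proves (a).

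For (b), we need a nonzero vector in $Z(\sigma,r)$ fixed by $\bar L^\vartheta\bar N$. Here $\cP_I=\cP_*$, and $\bar L^\vartheta$ is the product of the orthogonal groups of the Jordan components of $(L_0,y)$, of ranks $a_if$, say. Since $Z(\sigma,r)^{\bar N}=\bigotimes_iZ(\sigma,a_i)$, the claim follows from \eqref{eq-henderson}.

Now let $\mathcal L_\xi\subset M_\xi$ be the space on which $T_s=Q$ for all $s\in I$. In $M^K$, the $Q$-eigenvectors of $T_s$ are the $\cB_{\{s\}}$-invariant functions, and the groups $\cB_{\{s\}}$ with $s\in I$ generate $\cB_I$. So (a) shows that a nonzero element of $\mathcal L_\xi$ has all its components nonzero. With (b), it follows that every $\mathcal L_\xi$ is a line, and that projection gives compatible isomorphisms $\mathcal L_\xi\to\mathcal L_{\xi'}$ for $\xi'\subset\xi$.

Fix $y\in X_K$. For $g\in G_K$ of unit determinant, attach to the facet with stabilizer $g\cB_Ig^{-1}$ the line $\mathcal L_{\cB_Ig^{-1}\cdot y}$. This is a local system on the Bruhat--Tits building of $G_K$, equivariant under the orthogonal group of $y$ over $K$. The building is contractible, so the flat sections form a line. The orthogonal group acts on it by a character that is trivial on facet stabilizers. Every reflection fixes a facet, and reflections generate the group. Hence the flat sections are invariant.

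Letting $y$ vary, we obtain generators $b_\omega$ of the lines $M_\omega$ such that $\sum_{\omega\subset\xi}b_\omega\in\mathcal L_\xi$ for all $\xi$. On each $\cB_{\{s\}}$-orbit, they are then proportional to the generators in (a) by a common scalar. So $b_\omega\mapsto1_\omega$ commutes with every $T_s$.

Finally, $\Pi$ shifts the valuation of $\det_Ky$ by two. Both $M$ and $M^K$ are therefore induced, from the subalgebra generated by the $T_s$, from their parts where this valuation is $0$ or $1$. They are thus isomorphic over $\cH$.
\end{proof}

\section{Orthogonal periods of Speh representations}\label{sec-main}
We can now state the two main results.

\begin{thm}\label{thm-speh}
Let $\delta=\St(\rho,k)$ and $j\geq1$. If $\rho$ is odd, then $m(\U(\delta,j))$ is $1$ for even $k$ and $0$ for odd $k$. If $\rho$ is even, then
\[
m(\U(\delta,j))=\begin{cases}(k+1)^2&\text{if }j=1,\\2(k+1)^2-1&\text{if }j=2,\\2(k+1)^2&\text{if }j\geq3.\end{cases}
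\]
\end{thm}
\begin{proof}
For odd $\rho$, apply Propositions~\ref{prop-metic} and~\ref{prop-odd}. Let $\rho$ be even. The contragredient of $\U(\delta,j)$ is $\U(\St(\wt\rho,k),j)$. The equivalence (T4) for $\wt\rho$ and $r=kj$ takes it to an unramified twist of $\U(\St(1,k),j)$, since it preserves standard modules. The result follows from Propositions~\ref{prop-reduction} and~\ref{prop-even}.
\end{proof}

\begin{thm}\label{thm-unitary}
An irreducible unitary representation $\pi$ of $\GL_n(F)$ is distinguished by some orthogonal group if and only if it is metic, that is, if and only if every $\delta_i$ in \eqref{eq-tadic} is even.
\end{thm}
\begin{proof}
Necessity is Proposition~\ref{prop-metic}. If every $\delta_i$ is even, Theorem~\ref{thm-speh} shows that the $i$-th factor of \eqref{eq-tadic} is distinguished by some $\Or(x_i)$. A product of $\Or(x_i)$-distinguished representations of finite length is distinguished by $\Or(x_1\oplus\dots\oplus x_t)$, by the theorem of Blanc and Delorme \cite{BD} in the form \cite[Proposition 7.2]{Of}.
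\end{proof}

It remains to prove Propositions~\ref{prop-odd} and~\ref{prop-even}.

\subsection{Case 1: odd supercuspidal support}
\begin{prop}\label{prop-odd}
If $\rho$ is odd and $k$ is even, then $m(\U(\St(\rho,k),j))=1$.
\end{prop}
\begin{proof}
The representation $\St(\rho,k)$ is a quotient of $\nu^{(1-k)/2}\rho\times\dots\times\nu^{(k-1)/2}\rho$. Consider an orbit for which \eqref{eq-orbit} is nonzero in degree zero. By cuspidality, for each $a$ exactly one $V_{ab}$ is nonzero. We cannot have $b=a$, because $\rho$ is odd. If $a<b$, central characters force $b=a+1$. So the indices are paired as $(1,2),(3,4),\dots$. This determines the class of $x$ and the orbit, which contributes one dimension. Thus $m(\St(\rho,k))\le1$.

Let $\delta'=\St(\rho,k-1)$, which is odd. For hyperbolic $x$, the closed orbit of Lagrangian subspaces gives, by \eqref{eq-orbit}, a nonzero invariant form on $\nu^{-1/2}\delta'\times\nu^{1/2}\delta'$. The subrepresentation $\U(\delta',2)$ is not metic, so the form descends to the quotient $\St(\rho,k)\times\St(\rho,k-2)$. Proposition~\ref{prop-standard} now gives $m(\St(\rho,k))=1$.

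By the same proposition, $m(\Sigma(\St(\rho,k),j))=1$. No $\cK_i$ is distinguished, because each has a twist of the odd representation $\St(\rho,k+1)$ as a factor. We conclude by \eqref{eq-ladder}.
\end{proof}

\subsection{Case 2: the Iwahori block}
We now work over a $p$-adic field $K$, with residue field of odd order $Q$. Let $A=K^\times/K^{\times2}$, with Hilbert symbol $(\ ,\ )$, and let $\varepsilon\in A$ be the class of a nonsquare unit. Let $\sV$ be the space of functions on $A$. We identify it with $\D(\nu^s)$ by $\phi\mapsto\phi(x)|x|^{s/2}$.

For an integer $l\geq1$, let $I_l:\nu^{s}\times\nu^{s+l}\to\nu^{s+l}\times\nu^s$ be a nonzero intertwining operator. Its target is a standard module, so there is a unique operator $C(l)$ on $\sV\otimes\sV$ with $\res\circ I_l^*=C(l)\circ\res$. By naturality and induction in stages, the same identity holds when $I_l$ is applied in positions $i,i+1$ of any principal series. The operator on $\sV^{\otimes n}$ is then $C_i(l)$, which is $C(l)$ acting in those positions.

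Let $D$ have basis $\mathsf x,\mathsf y$, and put $[l]=(Q^{l/2}-Q^{-l/2})/(Q^{1/2}-Q^{-1/2})$. The six-vertex matrix $R(l)$ on $D\otimes D$ is given by
\begin{align*}
\mathsf{xx}&\mapsto[l+1]\,\mathsf{xx},&\mathsf{xy}&\mapsto\mathsf{xy}+[l]\,\mathsf{yx},\\
\mathsf{yy}&\mapsto[l+1]\,\mathsf{yy},&\mathsf{yx}&\mapsto\mathsf{yx}+[l]\,\mathsf{xy}.
\end{align*}

\begin{lem}\label{lem-factor}
For each $n$ there is a linear isomorphism $\sV^{\otimes n}\cong D^{\otimes n}\otimes D^{\otimes n}$ that takes every $C_i(l)$ to a nonzero multiple of $R_i(l)\otimes R_i(l)$.
\end{lem}
\begin{proof}
We first diagonalize $C(l)$. Realize $\nu^{s+l}\times\nu^s$ on functions on $K^2\setminus\{0\}$ that are homogeneous of degree $-l-1$. Let $x$ be a binary form of determinant $d$, and write $x(v)=x(v,v)$. Up to a power of $|d|$ that depends only on the central character, the kernel in \eqref{eq-res} attached to $\phi\in\sV\otimes\sV$ is
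\[
\phi\big(x(v),d\,x(v)\big)\,|x(v)|^{(l-1)/2}\,|d|^{(1-l)/4}.
\]
It is locally bounded, so it defines the invariant form on the whole representation. The kernel for $\nu^s\times\nu^{s+l}$ has $-l$ in place of $l$.

Fix an additive character $\psi$ of conductor $\cO_K$. We may take $I_l^*$ to be the Fourier transform with kernel $\psi(2\det(v,v'))$. Let $\gamma$ denote the Weil index. For $t\in K^\times$, the transform of $\psi(tx(v))$ is
\[
\gamma(x)\,(t,-d)\,|t|^{-1}|d|^{-1/2}\,\psi(-x(v)/td)
\]
by \cite{We}. Put $\Gamma(\omega)=\int\psi(t)\omega(t)|t|^{-1}dt$, defined by analytic continuation, and $\chi_c=(c,\cdot)$. Integrate against $\omega^{-1}(t)|t|^{-1}dt$ and continue analytically. This gives the functional equation of \cite{RS}: where $x(v)\ne0$, the transform of $\omega(x(v))$ is
\begin{equation}\label{eq-fe}
\frac{\Gamma(\omega\chi_{-d}\nu)}{\Gamma(\omega^{-1})}\,\gamma(x)\,|d|^{-1/2}\,(\omega\chi_{-d}\nu)^{-1}(-x(v)/d).
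\end{equation}

Let $\gamma_c$ be the Weil index of $\langle1,-c\rangle$. We have
\begin{gather*}
\gamma(x)\,(x(v),-d)=\gamma_{-d},\qquad\gamma_{ce}=(c,e)\gamma_c\gamma_e,\qquad\gamma_c^2=(c,-1),\\
\Gamma(\omega)\Gamma(\omega^{-1}\nu)=\omega(-1).
\end{gather*}
For $c,e\in A$, let $\phi_{c,e}(t_1,t_2)$ equal $(c,t_1)$ if $-t_1t_2=e$, and $0$ otherwise. Taking $\omega=\chi_c\nu^{(l-1)/2}$ in \eqref{eq-fe}, we get
\begin{equation}\label{eq-eigen}
C(l)\phi_{c,e}=g(c)\,g(ce)\,\phi_{c,e},\qquad g(c)=\Gamma(\chi_c\nu^{(l+1)/2})/\gamma_c.
\end{equation}
Explicitly,
\[
g(1)=\frac{1-Q^{(l-1)/2}}{1-Q^{-(l+1)/2}},\qquad g(\varepsilon)=\frac{1+Q^{(l-1)/2}}{1+Q^{-(l+1)/2}}.
\]
For the two classes of odd valuation $g(c)=Q^{l/2}$, because $\gamma_c$ is the normalized Gauss sum of $\chi_c$. These three values are in the ratio $1-[l]:1+[l]:[l+1]$.

Next, view $\sV^{\otimes n}$ as functions of $(t_1,\dots,t_n)\in A^n$. For $a\in A$, put $a^*=(-1)^{\operatorname{val}(a)}a$. The pairing $(a,b^*)$ is alternating and nondegenerate, so it equals $-1$ exactly when $a$ and $b$ are distinct and nontrivial. Let $u_i(a)$ translate both $t_i$ and $t_{i+1}$ by $a$, and put
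\[
u_i'(a)=(a^*,-t_it_{i+1})\,u_i(a^*).
\]
Each $u_i$ and $u_i'$ is a representation of $A$. For any such representation $u$, let $g(u)$ act by $g(c)$ on its $\chi_c$-eigenspace. The automorphism $*$ fixes $\chi_1$ and $\chi_\varepsilon$, so \eqref{eq-eigen} says that
\[
C_i(l)=g(u_i)\,g(u_i').
\]

The commutator of $u_i(a)$ and $u'_{i\pm1}(b)$ is $(a,b^*)$, and all other pairs of these operators commute. Thus
\[
u_1,\ u_2',\ u_3,\ \dots\qquad\text{and}\qquad u_1',\ u_2,\ u_3',\ \dots
\]
are two commuting families with the same relations. A monomial $\prod_iu_i(a_i)u_i'(b_i)$ is, up to sign, a translation of $A^n$ times a character. Its trace is zero unless all $a_i$ and $b_i$ are trivial.

Let $\mathsf p_a$, for $a\in A\setminus\{1\}$, be the three Pauli matrices on $D$, with $\mathsf p_\varepsilon$ the diagonal one. Let $v_i(a)=-\mathsf p_a\otimes\mathsf p_a$, acting in positions $i,i+1$ of $D^{\otimes n}$, and let $v_i(1)=1$. The families $(v_i\otimes1)_i$ and $(1\otimes v_i)_i$ satisfy the same relations as the two families above, and their nontrivial monomials also have trace zero. We thus have two representations of one finite group, both of dimension $4^n$, with the same character. They are isomorphic.

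The representation $v_i$ acts on $\mathsf{xy}-\mathsf{yx}$ by $\chi_1$, on $\mathsf{xy}+\mathsf{yx}$ by $\chi_\varepsilon$, and on the span of $\mathsf{xx}$ and $\mathsf{yy}$ by the two ramified characters. Hence $g(v_i)$ is a nonzero multiple of $R_i(l)$.
\end{proof}

Write $\delta[a,b]$ for the twisted Steinberg subrepresentation of $\nu^b\times\nu^{b-1}\times\dots\times\nu^a$.

\begin{lem}\label{lem-steinberg}
Let $k=b-a+1$. Restriction from the principal series identifies $\D(\delta[a,b])$ with $\sV^{\otimes k}\big/\sum_{i<k}\ker C_i(1)$.
\end{lem}
\begin{proof}
Dualizing the usual resolution of the Steinberg representation \cite[Chapter X]{BW} gives an exact sequence
\[
0\to\delta[a,b]\to\pi^0\to\pi^1\to\dots\to\pi^{k-1}\to0.
\]
Here $\pi^0=\nu^b\times\dots\times\nu^a$, and $\pi^h$ is the direct sum of its quotients induced from characters of the standard parabolic subgroups of semisimple rank $h$. Proposition~\ref{prop-standard}(2) applies to each summand.

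The trivial representation of an orthogonal group has no higher homology. Indeed, the cohomology of a connected reductive $p$-adic group with trivial coefficients is the exterior algebra on its continuous homomorphisms to $\C$ \cite[Chapter X]{BW}. For a special orthogonal group these are zero, except for the hyperbolic plane, where a reflection acts on them by $-1$.

So $H_i(\pi^h)=0$ for $i>0$. By descending induction on $h$, the same holds for the kernels in the sequence. Therefore
\[
\D(\pi^1)\to\D(\pi^0)\to\D(\delta[a,b])\to0
\]
is exact. The image of the $i$-th summand of $\D(\pi^1)$ is $\sV^{\otimes(i-1)}\otimes N\otimes\sV^{\otimes(k-i-1)}$, where $N$ consists of the forms on $\nu^{s+1}\times\nu^s$ that factor through its one-dimensional quotient. These forms vanish on the image of $I_1$, so $N\subset\ker C(1)$. Both spaces have dimension $7$: there are seven classes of binary forms, and $C(1)$ has rank $9$ by Lemma~\ref{lem-factor}.
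\end{proof}

The kernel of $R(1)$ is spanned by $\mathsf{xy}-\mathsf{yx}$. Hence $D^{\otimes k}/\sum_i\ker R_i(1)$ is the space $Y_k$ of homogeneous polynomials of degree $k$ in $\mathsf x,\mathsf y$. We write $z_a$ for the monomial of degree $a$ in $\mathsf x$, in whichever space $Y_k$ is under discussion.

\begin{lem}\label{lem-kernel}
There is a linear map $\Phi:Y_k\otimes Y_k\to Y_{k+1}\otimes Y_{k-1}$ with the following properties.
\begin{enumerate}
\item Its kernel is spanned by a vector $\zeta=\sum_{a=0}^kc_a\,z_{k-a}\otimes z_a$ with all $c_a\ne0$.
\item Let $Y=Y_k^{\otimes j}$, and let $\Phi_i$ be $\Phi$ acting in positions $i,i+1$. There is an isomorphism $\D(\Sigma(\St(1,k),j))\cong Y\otimes Y$ under which the forms that vanish on $\cK_i$ correspond to $\ker(\Phi_i\otimes\Phi_i)$, for every $i$.
\end{enumerate}
\end{lem}
\begin{proof}
Moving $\nu^0$ to the right by means of $I_{k-1},\dots,I_1$ gives a map
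\[
\nu^0\times\nu^{k-1}\times\dots\times\nu^1\to\nu^{k-1}\times\dots\times\nu^1\times\nu^0.
\]
The target has socle $\delta[0,k-1]$. This representation occurs in $\nu^0\times\delta[1,k-1]$ once, as its unique irreducible quotient. So we obtain a map $T:\nu^0\times\delta[1,k-1]\to\delta[0,k-1]$. In terms of Lemma~\ref{lem-steinberg}, $\res\circ T^*$ is induced by
\begin{equation}\label{eq-product}
C_1(k-1)\,C_2(k-2)\cdots C_{k-1}(1).
\end{equation}

Let $\partial:D^{\otimes k}\to D\otimes Y_{k-1}$ be $R_1(k-1)\cdots R_{k-1}(1)$ followed by the natural projection. In the basis of words, each $R_i(l)$ has nonnegative entries and positive diagonal entries, and it preserves the number of letters $\mathsf x$. In particular $\partial\ne0$. By Lemmas~\ref{lem-factor} and~\ref{lem-steinberg}, $\partial\otimes\partial$ factors through $Y_k\otimes Y_k$. So $\partial$ factors through $Y_k$, and
\[
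\partial z_a=\alpha_a\,\mathsf x\otimes z_{a-1}+\beta_a\,\mathsf y\otimes z_a,\qquad\alpha_0=\beta_k=0.
\]
Representing $z_a$ by a word that begins with $\mathsf x$ shows that $\alpha_a>0$ for $a>0$. Likewise $\beta_a>0$ for $a<k$.

Define $\Phi$ to be $1\otimes\partial$ followed by the multiplication $Y_k\otimes D\to Y_{k+1}$. Thus
\[
\Phi(z_b\otimes z_a)=\alpha_a\,z_{b+1}\otimes z_{a-1}+\beta_a\,z_b\otimes z_a.
\]
It preserves the degree $a+b$. In degrees below $k$ it is injective, as one sees from the largest $a$ that occurs in a given vector. In degrees above $k$ it is injective, as one sees from the smallest $a$. In degree $k$ its kernel is defined by $\alpha_ac_a+\beta_{a-1}c_{a-1}=0$ for $1\le a\le k$. This proves (1).

Now consider the composite
\[
\iota:\delta[0,k]\times\delta[1,k-1]\hookrightarrow\delta[1,k]\times\nu^0\times\delta[1,k-1]\xrightarrow{1\times T}\delta[1,k]\times\delta[0,k-1].
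\]
Its source and target are standard modules. By Proposition~\ref{prop-standard} and Lemma~\ref{lem-steinberg}, their spaces $\D$ are the quotients of $\sV^{\otimes2k}$ by the sum of the $\ker C_h(1)$ over $h\ne k+1$ and over $h\neq k$, respectively. By naturality of $\res$ and induction in stages, $\iota^*$ is induced by \eqref{eq-product} acting on the last $k$ factors. Lemma~\ref{lem-factor} turns this map into a nonzero multiple of $\Phi\otimes\Phi$. In particular $\iota\ne0$. So $\iota$ is, up to twist, the embedding in \eqref{eq-length-two}.

In the same way, $\D(\Sigma(\St(1,k),j))$ and $\D(\cK_i)$ are quotients of $\sV^{\otimes kj}$ by sums of subspaces $\ker C_h(1)$. Restriction to $\cK_i$ is induced by \eqref{eq-product} acting on the $(i+1)$-st group of $k$ factors. One application of Lemma~\ref{lem-factor}, with $n=kj$, gives (2) for all $i$ at once.
\end{proof}

\begin{prop}\label{prop-even}
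The multiplicity $m(\U(\St(1,k),j))$ is $(k+1)^2$ for $j=1$, is $2(k+1)^2-1$ for $j=2$, and is $2(k+1)^2$ for $j\geq3$.
\end{prop}
\begin{proof}
Let $Z_i=\ker\Phi_i=Y_k^{\otimes(i-1)}\otimes\zeta\otimes Y_k^{\otimes(j-i-1)}$. By \eqref{eq-ladder} and Lemma~\ref{lem-kernel},
\begin{equation}\label{eq-intersection}
\D(\U(\St(1,k),j))\cong\bigcap_{i=1}^{j-1}\big(Z_i\otimes Y+Y\otimes Z_i\big).
\end{equation}
The space $Y$ has a basis of words of length $j$ in the letters $z_0,\dots,z_k$. Say that a word is \emph{marked at $i$} if it has $z_kz_0$ in positions $i,i+1$. Since $k\geq1$, no word is marked at two consecutive places.

For a word $w$, let $b_w$ be obtained by replacing each marked pair by $\zeta$. The lexicographically leading term of $b_w$ is a nonzero multiple of $w$, so the $b_w$ form a basis of $Y$. Those with $w$ marked at $i$ lie in $Z_i$, and there are $\dim Z_i$ of them. Hence they span $Z_i$. It follows that \eqref{eq-intersection} has as a basis the vectors $b_w\otimes b_{w'}$ such that, for each $i<j$, at least one of $w$ and $w'$ is marked at $i$.

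For $j=1$ there is no condition, and we get $(k+1)^2$ pairs. For $j=2$ we get $2(k+1)^2-1$ pairs. For $j\geq3$, one word must be marked at all odd places and the other at all even places. The two ways of assigning these roles exclude each other, and each leaves exactly two letters free. This gives $2(k+1)^2$ pairs.
\end{proof}

\end{document}
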